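\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\spt}{spt}
\newcommand{\II}{\mathrm{II}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title{Convergence of the Lagrangian mean curvature flow under a pinching condition on the Lagrangian angle}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\bf Abstract.} In this paper, we show that a small oscillation of the Lagrangian angle is enough for the Lagrangian mean curvature flow to converge. Let $\Sigma$ be a special Lagrangian graph in the cotangent bundle of a closed Riemannian manifold. We prove that every closed embedded Lagrangian which is exact relative to $\Sigma$, and whose angle has small oscillation, flows smoothly to $\Sigma$. We assume no graph condition, no bound on curvature or volume, and no closeness to $\Sigma$. In particular, the nearby Lagrangian conjecture holds under this pinching condition. We prove the same convergence in the Hamiltonian isotopy class of any unobstructed special Lagrangian in a compact Calabi-Yau manifold. This is a pinched form of the Thomas-Yau conjecture, and it answers a question of Neves for each fixed special Lagrangian. The main new tool is a two-point maximum principle in Floer cohomology.

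\section{Introduction}

Special Lagrangian submanifolds of a Calabi-Yau manifold are calibrated \cite{HL}, so they minimize volume in their homology classes. The mean curvature flow in such a manifold keeps a submanifold Lagrangian \cite{S96}, and Thomas-Yau \cite{TY} proposed to find special Lagrangians as its limits. They conjectured that the flow exists for all time and converges if the variation of the Lagrangian angle, or the volume, is too small for the initial Lagrangian to break into pieces (see also \cite{Joyce}). The cotangent bundle $T^*X$ of a Riemannian manifold is in general only almost K\"ahler. There Smoczyk-Wang \cite{SW} and Smoczyk-Tsui-Wang \cite{STW} developed a generalized flow, with Lagrangian isotopy problems in view. The model problem is Arnold's nearby Lagrangian conjecture: is every closed exact embedded Lagrangian in $T^*X$ Hamiltonian isotopic to the zero section?

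In both settings an oriented Lagrangian $L$ has a Lagrangian angle $\theta$, and $L$ is special if $\theta$ is constant. We call $L$ graded if a real-valued branch of $\theta$ has been chosen. The flow is
\begin{equation}\label{flow}
\frac{\partial F}{\partial t}=J\nabla\theta .
\end{equation}
Jin-Liu proved the following stability theorem for it.

\begin{thm}[Jin-Liu \cite{JL}]\label{JLthm}
Let $\hat\chi$ be a closed $1$-form on a closed Riemannian manifold $(X,g)$ whose graph $\Sigma$ is special Lagrangian. If $\|D^2u_0\|_{C^0}$ is sufficiently small, then the flow \eqref{flow} starting from the graph of $\hat\chi+du_0$ exists for all time and converges exponentially to $\Sigma$.
\end{thm}

The case of the zero section over a manifold of positive curvature is in \cite{STW}. There are many other convergence theorems. Those of H.~Li \cite{HLi} and Collins-Jacob-Lin \cite{CJL} ask for a mean curvature that is small compared with a bound on the second fundamental form. Those of Tsai-Wang \cite{TW}, Lotay-Schulze \cite{LS} and Lee-Tsai \cite{LT} ask for closeness to a given minimal submanifold. Others use a convexity-type condition on the tangent planes \cite{SW02,LW} or a symmetry \cite{TY,LO}.

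On the other hand, Neves \cite{Neves} showed that every Hamiltonian isotopy class in a Calabi-Yau surface contains a Lagrangian whose flow becomes singular. In the class of a special Lagrangian, the oscillation of the angle in his examples can be made arbitrarily close to $\pi$. He asked whether there are such examples with arbitrarily small oscillation. See \cite{Sz,SS} for recent work on singularities.

In this paper, we prove convergence from a hypothesis on the single function $\theta$. Throughout, $n\geqslant2$, and $\lambda$ denotes the Liouville form. The main result is the following.

\begin{thm}\label{mainA}
Let $(X,g)$ be a closed connected oriented Riemannian $n$-manifold, and let $\hat\chi$ be a closed $1$-form whose graph $\Sigma$ is special Lagrangian. There is $\varepsilon>0$, depending only on $g$ and $\hat\chi$, with the following property. Let $L\subset T^*X$ be a closed connected embedded graded Lagrangian such that $(\lambda-\hat\chi)|_L$ is exact and
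\[
\osc_L\theta<\varepsilon .
\]
Then the flow \eqref{flow} starting from $L$ exists smoothly for all time, stays embedded, and converges exponentially to $\Sigma$ in $C^\infty$. Moreover, $L$ is Hamiltonian isotopic to $\Sigma$.
\end{thm}

The zero section is always special Lagrangian, and closed exact Lagrangians can always be graded \cite{Kragh}. Hence we obtain the following.

\begin{cor}\label{nearby}
A closed connected exact embedded Lagrangian in $T^*X$ is Hamiltonian isotopic to the zero section if the oscillation of its angle is less than a constant $\varepsilon(g)>0$.
\end{cor}

A counterexample to the unrestricted conjecture in high dimension has recently been announced \cite{OAI}. By Corollary \ref{nearby}, the oscillation of the angle is at least $\varepsilon(g)$ on the whole Hamiltonian isotopy class of any counterexample.

In Calabi-Yau manifolds we prove the corresponding case of the Thomas-Yau conjecture.

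\begin{thm}\label{mainB}
Let $\Sigma$ be a closed connected embedded special Lagrangian in a compact Calabi-Yau manifold $M$, and assume that $\Sigma$ is unobstructed (Definition \ref{ess}). There is $\varepsilon>0$, depending only on $M$ and $\Sigma$, with the following property. If $L$ is Hamiltonian isotopic to $\Sigma$ and $\osc_L\theta<\varepsilon$, then the mean curvature flow of $L$ exists smoothly for all time, stays embedded, and converges exponentially to $\Sigma$ in $C^\infty$.
\end{thm}

Unobstructedness is the Floer-theoretic hypothesis of the Thomas-Yau uniqueness theorem, and it is automatic for $n=2$. So the answer to the question of Neves is negative for every fixed special Lagrangian.

Both theorems rest on a local statement in which the pinching constant depends only on the dimension. Let $U_\delta$ be the $\delta$-neighborhood of $\Sigma$. The degree of an oriented immersion into $U_\delta$ means the degree of its projection to $\Sigma$.

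\begin{thm}\label{mainC}
There is $\varepsilon_n>0$, depending only on $n$, with the following property. Let $\Sigma$ be a closed connected embedded special Lagrangian in a cotangent bundle or a Calabi-Yau manifold as above. Then there is $\delta>0$ such that every closed graded Lagrangian immersion $L\to U_\delta$ of degree one with $\osc_L\theta\leqslant\varepsilon_n$ is an embedding. Its flow exists smoothly for all time, stays embedded, is a graph over $\Sigma$ for $t\geqslant1$, and converges exponentially in $C^\infty$ to a special Lagrangian $\Sigma'$ that is Hamiltonian isotopic to $L$. If $L$ is exact in a Weinstein neighborhood of $\Sigma$, then $\Sigma'=\Sigma$.
\end{thm}

\begin{rem}
A small angle does not make $L$ a graph. In a small Darboux ball centered on $\Sigma$, take the quadratic Hamiltonian of an element of $\mathfrak{su}(n)$ and multiply it by a cutoff function of $\kappa\log|z|$. The differential of the time-one map is within $O(\kappa)$ of $SU(n)$. Thus the image of $\Sigma$ has arbitrarily small angle, while its tangent plane at the center can be any special Lagrangian plane.

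Our constants come partly from compactness arguments and are not explicit. We do not claim that $\varepsilon$ in Theorems \ref{mainA} and \ref{mainB} can be chosen independently of $\Sigma$.
\end{rem}

The first difficulty is to locate $L$. In a Calabi-Yau manifold a small angle bounds the volume, so one can take a limit of currents and identify it by the degree argument of Thomas-Yau. Y.~Li \cite{YLi} developed this idea into quantitative estimates for exact Lagrangians (see also \cite{AI}), and section \ref{sec-CY} is a qualitative version of it. In $T^*X$ the form $\Omega$ is not closed and the geometry is unbounded along the fibers, so there is no volume bound to start from. Our substitute is a doubling of variables. For functions this is the method of Ishii-Lions \cite{IL} (see also \cite{AC}), and Li-Wei \cite{LiWei} applied it to special Lagrangian graphs in dimension three. Since $L$ is not a graph, there is no function to maximize. We replace the maximum point by a generator of degree zero of a Floer complex in $T^*(X\times X)$. A concave test function then forces the angles at two points of $L$ to differ by a definite amount.

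The second difficulty is that $L$ may have arbitrary curvature at small scales, so the estimates of \cite{JL} cannot be started. We show that an area ratio close to one passes from each scale to the next without loss. This follows the classical scheme for quasi-minimizers \cite{AP}; Li-Sz\'ekelyhidi \cite{LiSz} also treat time slices with small angle as almost minimal. White's theorem \cite{White} then bounds the curvature for positive times.

The paper is organized as follows. In section \ref{sec-2}, we recall the angle and the degree of an intersection point. In section \ref{sec-3}, we derive the evolution equations. In section \ref{sec-4}, we prove that a Lagrangian with small angle is close to $\Sigma$. In section \ref{sec-5}, we prove the long-time existence. In section \ref{sec-6}, we prove the exponential convergence and the main theorems.

\section{Preliminaries}\label{sec-2}

\subsection{The Lagrangian angle and the flow}
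Let $(M,\omega,G,J)$ be a compact Calabi-Yau manifold with parallel unit $(n,0)$-form $\Omega$, or the cotangent bundle of a closed oriented Riemannian manifold $(X,g)$. In the second case the Levi-Civita connection splits $TM$ into horizontal and vertical copies of $TX$. Then $G=g\oplus g$, $J$ maps horizontal vectors to vertical ones, and $\Omega$ is the complex linear extension of the volume form of $g$ \cite{STW}.

The angle of an oriented Lagrangian is defined by $\Omega|_L=e^{i\theta}dV$. The flow \eqref{flow} of a closed graded Lagrangian has a unique short-time solution, which is again a graded Lagrangian \cite{S96,SW,STW}. Since $\omega(J\nabla\theta,\cdot)|_L=-d\theta$, the flow is an exact isotopy. It is therefore induced by a Hamiltonian isotopy as long as it stays embedded.

For a symmetric form $A$ with eigenvalues $\lambda_j$, put
\[
\Phi(A)=\sum_j\arctan\lambda_j .
\]
Let $\ind_\pm(A)$ be the number of positive, respectively negative, eigenvalues. We write $A(\xi)$ for $A(\xi,\xi)$. In $T^*X$, a Lagrangian plane transverse to the fiber is the graph of a symmetric form $A$ over the horizontal space, and its angle is $\Phi(A)$ modulo $\pi$. For the graph of a closed $1$-form $\chi$ we have $A=\nabla\chi$.

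\subsection{The degree of an intersection point}
Let $(P_0,\theta_0)$ and $(P_1,\theta_1)$ be transverse graded Lagrangian planes. There are an orthonormal basis $e_j$ of $P_0$ and numbers $\alpha_j\in(0,\pi)$ such that the vectors $e^{i\alpha_j}e_j$ span $P_1$. The degree \cite{Seidel,TY} is the locally constant integer
\[
\mu(P_0,P_1)=\frac1\pi\Big(\sum_j\alpha_j+\theta_0-\theta_1\Big).
\]
In particular,
\begin{equation}\label{deg0}
\mu(P_0,P_1)=0\quad\text{implies}\quad\theta_1>\theta_0 .
\end{equation}
In a cotangent bundle, if $P_j$ is the graph of $A_j$ and $\theta_j=\Phi(A_j)+k_j\pi$, then
\begin{equation}\label{degree}
\mu(P_0,P_1)=\ind_-(A_1-A_0)+k_0-k_1 .
\end{equation}
This is clear for $A_0=0$. The general case follows by subtracting $sA_0$ from both forms, $0\leqslant s\leqslant1$.

A Hamiltonian deformation of a graded Lagrangian always carries the grading obtained by continuity. When it is defined, the Floer cohomology $HF^*(L_0,L_1)$ is invariant under such deformations. It is computed by a complex generated by the intersection points and graded by $\mu$.

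\begin{defi}\label{ess}
A pair $(L_0,L_1)$ of closed embedded graded Lagrangians is essential if any two transverse Hamiltonian deformations $L_0'$, $L_1'$ of them have an intersection point with $\mu(L_0',L_1')=0$. We call $\Sigma$ unobstructed if $(\Sigma,\Sigma)$ is essential.
\end{defi}

A pair is essential whenever $HF^0(L_0,L_1)$ is defined and nonzero. In particular, a special Lagrangian is unobstructed in this sense if it is relatively spin and has a bounding cochain \cite{FOOO}. This is the case if $n=2$, or if $\Sigma$ is spin and $H^2(\Sigma;\mathbb Q)=0$. We will use only the property in Definition \ref{ess}.

In cotangent bundles we use the following theorem, with $\mathbb Z/2$ coefficients.

\begin{thm}[Fukaya-Seidel-Smith, Nadler, Abouzaid \cite{FSS,Nadler,Ab}]\label{FSS}
Let $L\subset T^*X$ be a closed connected exact embedded graded Lagrangian. Then the projection $L\to X$ is a homotopy equivalence, and $L$ is isomorphic in the Fukaya category to a shift of the zero section $X$. In particular, for some $s\in\mathbb Z$,
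\[
HF^*(L,X)\cong H^{*-s}(X)\quad\text{and}\quad HF^*(X,L)\cong H^{*+s}(X).
\]
\end{thm}

Translation by a closed form $\hat\chi$ is a symplectomorphism, and it preserves degrees by \eqref{degree}. So the theorem also holds with the graph of $\hat\chi$ in place of the zero section, when $(\lambda-\hat\chi)|_L$ is exact.

\subsection{Two inequalities for the angle}

\begin{lem}\label{alg}
Let $A$, $B$ be symmetric forms on a Euclidean space $V$, and let $\nu\in V$ be a unit vector.
\begin{enumerate}
\item If $\ind_+(A-B)\leqslant m$, then $\Phi(A)\leqslant\Phi(B)+m\pi$.
\item If the form $A(\xi)-B(\xi+t\nu)+2t^2$ on $V\times\R$ has $\ind_+\leqslant m$, then $\Phi(A)\leqslant\Phi(B)+m\pi-\frac{5\pi}6$.
\end{enumerate}
\end{lem}

\begin{proof}
By interlacing of eigenvalues, adding a nonnegative form of rank one raises $\Phi$ by an amount in $[0,\pi)$. In (1) we have $A\leqslant B+R$ with $R\geqslant0$ of rank at most $m$, and (1) follows.

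For (2), replacing $A$ by $A-\sigma I$ and letting $\sigma\searrow0$, we may assume $b:=A(\nu)+2\neq0$. In the variables $\xi'=\xi+t\nu$ and $t$, the form equals
\[
b\Big(t-\frac{A(\xi',\nu)}b\Big)^2+(A'-B)(\xi'),\qquad A'=A-\frac{A\nu\otimes A\nu}b .
\]
Since $iA(I+iA)^{-1}A=A-A(I+iA)^{-1}$, we have
\[
\frac{\det(I+iA')}{\det(I+iA)}=1-\frac ib\,\nu^TA(I+iA)^{-1}A\nu=\frac{2+a}b,\qquad a=\nu^TA(I+iA)^{-1}\nu .
\]
The argument of the left side is $\Phi(A')-\Phi(A)$ modulo $2\pi$. Since $|a|\leqslant1$, we have $|\arg(2+a)|\leqslant\pi/6$.

If $b>0$, then $\Phi(A')-\Phi(A)\in(-\pi,0]$, so this difference is at least $-\pi/6$. In this case $\ind_+(A'-B)\leqslant m-1$. If $b<0$, then $\Phi(A')-\Phi(A)\in[0,\pi)$, so this difference is at least $5\pi/6$. In this case $\ind_+(A'-B)\leqslant m$. In both cases we conclude by applying (1) to $A'$ and $B$.
\end{proof}

\section{Evolution equations along the flow}\label{sec-3}

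We write $H$ for the mean curvature vector and $\II$ for the second fundamental form.

\begin{lem}\label{var}
There are smooth vector-valued functions $E$ and $Y$ on the bundle of unoriented Lagrangian planes, both zero if $d\Omega=0$, with the following properties. On every Lagrangian, $J\nabla\theta=H+E$. Under a normal variation with velocity $J\nabla f$,
\begin{equation}\label{vartheta}
\dot\theta=\Delta f+\langle Y,\nabla f\rangle .
\end{equation}
\end{lem}

\begin{proof}
On $L$ we have $\iota_{J\nabla f}\Omega=ie^{i\theta}\iota_{\nabla f}dV$. Differentiating $\Omega|_L=e^{i\theta}dV$ by Cartan's formula gives
\[
i\dot\theta-\langle H,J\nabla f\rangle=i\Delta f-\langle\nabla\theta,\nabla f\rangle+\frac{d\Omega(J\nabla f,e_1,\dots,e_n)}{\Omega(e_1,\dots,e_n)},
\]
where $e_1,\dots,e_n$ is any basis of the tangent plane. The real and imaginary parts give the two statements.
\end{proof}

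Along the flow, $\partial_t\theta=\Delta\theta+\langle Y,\nabla\theta\rangle$. Hence $\max\theta$ does not increase and $\min\theta$ does not decrease. We extend $E$ smoothly to all $n$-planes. The flow is then the mean curvature flow plus a term of first order. By the Schauder theory for local graphs, in a compact region a bound for $\II$ gives bounds for all its derivatives at later times, and the flow can be continued as long as $\II$ is bounded.

From now on $\Sigma$ is a closed connected embedded special Lagrangian. Except in section \ref{sec-cot}, we multiply $\Omega$ by a unit constant so that $\theta_\Sigma=0$. Constants denoted by $C$ depend only on $M$ and $\Sigma$. Let $d$ be the distance to $\Sigma$. The next computation is similar to those in \cite{TW,LS}.

\begin{lem}\label{dist}
There are $\delta_*>0$ and $C_0$ such that $\max_{L_t}d\leqslant e^{C_0t}\max_{L_0}d$ as long as $L_t\subset U_{\delta_*}$.
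\end{lem}

\begin{proof}
Let $f=d^2/2$, and let $P$ be the tangent plane of $L_t$ at $z=\exp_x(d\,\nu)$, where $x\in\Sigma$ and $\nu$ is a unit normal. Then
\[
(\partial_t-\Delta)f=\langle E(z,P),\nabla^Mf\rangle-\tr_P(\nabla^M)^2f .
\]
Identify $T_zM$ with $T_xM$ by parallel transport, and let $\Pi$ be the projection to the normal space of $\Sigma$. The Jacobi equation gives
\[
\nabla^Mf=d\,\nu,\qquad(\nabla^M)^2f=\Pi-d\,\langle\II_\Sigma,\nu\rangle+O(d^2).
\]
Put $\sigma^2=\tr_P\Pi$, so that $P$ is within $C\sigma$ of $T_x\Sigma$. Then
\[
(\partial_t-\Delta)f=d\,\langle E(x,T_x\Sigma)+H_\Sigma,\nu\rangle-\sigma^2+O(d\sigma+d^2).
\]
The first term vanishes because $\theta_\Sigma$ is constant. Thus $(\partial_t-\Delta)f\leqslant Cf$, and the maximum principle applies.
\end{proof}

Fix a Weinstein chart, which identifies a neighborhood of $\Sigma$ with a neighborhood of the zero section in $T^*\Sigma$. In Theorem \ref{mainA} we use translation by $-\hat\chi$. For a $C^1$-small closed form $\chi$ on $\Sigma$, let $\vartheta[\chi]$ be the angle of its graph. It is a smooth function of $(x,\chi,\nabla\chi)$. By \eqref{vartheta}, its linearization at $\chi=0$ in the direction $df$ is
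\[
\mathcal Lf=\Delta f+\langle Y,\nabla f\rangle .
\]
Fix $\sigma_0>0$ such that $\vartheta$ is uniformly elliptic on $\{\|\chi\|_{C^1}\leqslant\sigma_0\}$. For such graphs the flow is
\begin{equation}\label{graphflow}
\partial_t\chi=d\big(\vartheta[\chi]\big).
\end{equation}

\begin{lem}\label{ift}
Every sufficiently small class $a\in H^1(\Sigma;\R)$ contains a smooth form $\chi^a$ with constant angle, such that $\|\chi^a\|_{C^1}\leqslant C|a|$ and $\|\chi^a\|_{C^k}\leqslant C_k$ for all $k$.
\end{lem}

\begin{proof}
Consider the map $(f,c)\mapsto\mathcal Lf-c$ from $\{f\in C^{2,\alpha}:\int f=0\}\times\R$ to $C^\alpha$. It has index zero, and it is injective by the maximum principle. So the implicit function theorem solves $\vartheta[h_a+df]=c$, where $h_a$ is the harmonic form in $a$. The Schauder estimates give the higher order bounds.
\end{proof}

\section{The $C^0$-estimate}\label{sec-4}

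In this section, we prove that a Lagrangian with small angle in the class of $\Sigma$ lies close to $\Sigma$. The flow is not used.

\subsection{The case of cotangent bundles}\label{sec-cot}
Let $\Sigma$ be the graph of $\hat\chi$. Let $L$ be a closed connected embedded graded Lagrangian with $(\lambda-\hat\chi)|_L$ exact. Give $X\times X$ the product metric and put
\[
W=\nabla\hat\chi\oplus(-\nabla\hat\chi).
\]
Since $\Sigma$ is special Lagrangian, $\Phi(W)=0$.

The next lemma is our two-point maximum principle. If $L'$ and $L$ are the graphs of $\hat\chi+du'$ and $\hat\chi+du$, it holds with $m=0$ at a maximum point of $u'(x)-u(y)-\psi(x,y)$.

\begin{lem}\label{twopoint}
Let $L'$ be a Hamiltonian deformation of $L$, with angle $\theta'$. Let $\psi\in C^\infty(X\times X)$ and $\sigma>0$. Then there are a function $\tilde\psi$ with $\|\tilde\psi-\psi\|_{C^2}\leqslant\sigma$, points $z'=(x,p')\in L'$ and $z=(y,p)\in L$, symmetric forms $A$ on $T_xX$ and $B$ on $T_yX$, and an integer $m$ such that
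\begin{gather}
p'-\hat\chi=d_x\tilde\psi,\qquad p-\hat\chi=-d_y\tilde\psi,\label{tp1}\\
\ind_+\big(A\oplus(-B)-W-\nabla^2\tilde\psi\big)=m,\label{tp2}\\
\theta'(z')-\theta(z)\leqslant\Phi(A)-\Phi(B)-m\pi+\sigma .\label{tp3}
\end{gather}
\end{lem}

\begin{proof}
Let $\bar L$ be the image of $L$ under $p\mapsto-p$, graded by $-\theta$. Put $\Lambda=L'\times\bar L\subset T^*(X\times X)$. By Sard's theorem we can choose $\tilde\psi$ so that the graph $\Gamma$ of $\hat\chi\oplus(-\hat\chi)+d\tilde\psi$ is transverse to $\Lambda$. We grade $\Gamma$ by $\Phi(W+\nabla^2\tilde\psi)$.

The reflection reverses the sign of $\omega$, and by \eqref{degree} it exchanges the two arguments of $\mu$. Hamiltonian invariance, the K\"unneth formula and Theorem \ref{FSS} give
\[
HF^*(\Lambda,\Gamma)\cong HF^*(L,\Sigma)\otimes HF^*(\Sigma,L)\cong H^*(X\times X),
\]
since the two shifts cancel. So there is an intersection point with $\mu(\Lambda,\Gamma)=0$. It gives points $z'$ and $z$ satisfying \eqref{tp1}.

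Perturb the planes $T_{z'}L'$ and $T_zL$ so that they become transverse to the fibers. We can do this without changing the degree, and changing each angle by at most $\sigma/2$. The new planes are graphs of forms $A$ and $B$, with angles $\Phi(A)+k\pi$ and $\Phi(B)+l\pi$. Put $m=l-k$. Then \eqref{tp3} holds, and by \eqref{degree} the vanishing of the degree is \eqref{tp2}.
\end{proof}

\begin{pro}\label{C0cot}
For every $\delta>0$ there is $\varepsilon>0$, depending only on $g$, $\hat\chi$ and $\delta$, such that $\osc_L\theta<\varepsilon$ implies $|p-\hat\chi|\leqslant\delta$ on $L$.
\end{pro}

\begin{proof}
{\it Step 1: the test function.} Let $\rho(x,y)$ be the distance function of $g$. When $\rho$ is positive and less than half the injectivity radius, identify $T_xX$ and $T_yX$ by parallel transport along the shortest geodesic from $x$ to $y$. Let $\nu$ be its unit tangent. On vectors of the form $\Xi=(\xi,\xi+t\nu)$ we have
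\begin{equation}\label{second}
d\rho(\Xi)=t,\qquad\nabla^2\rho(\Xi)\leqslant C\rho|\xi|^2,\qquad W(\Xi)\leqslant C\big(\rho|\xi|^2+|t||\xi|+t^2\big).
\end{equation}
The second inequality is the second variation formula, applied to a field whose normal part is parallel. With this constant $C$, choose $N\geqslant3$ such that
\[
C(|t||\xi|+t^2)\leqslant\tfrac1{10n}|\xi|^2+(N-3)t^2 .
\]
Then choose $r>0$, less than a quarter of the injectivity radius, such that
\[
Nr\leqslant\delta\quad\text{and}\quad C(1+Nr)r\leqslant\tfrac1{10n}.
\]

The linearization of $\Phi$ at $W$ is the elliptic operator $\mathcal L_W=\tr\big((I+W^2)^{-1}\nabla^2\big)$. Solve $\mathcal L_Ww=-1$ in $\{\rho>r/8\}$ with zero boundary values, and cut off $w$ near the boundary. This gives $w\in C^\infty(X\times X)$ with $w=0$ on $\{\rho\leqslant r/8\}$ and $\mathcal L_Ww=-1$ on $\{\rho\geqslant r/2\}$. Since $\Phi(W)=0$, we can fix $s\in(0,1)$ such that
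\begin{equation}\label{schoice}
s|\nabla^2w|\leqslant\tfrac1{100n},\qquad\Phi(W+s\nabla^2w)\leqslant-\tfrac s2\quad\text{on }\{\rho\geqslant r/2\}.
\end{equation}

Let $\phi$ be a smooth convex function on $\R$ with $\phi(a)=0$ for $a\leqslant-1$ and $\phi(a)=a$ for $a\geqslant1$. Convexity gives $\phi\leqslant2\phi'$ on $[-1,1]$. For $0<\tau<r/2$ put
\[
v(\rho)=N\tau\,\phi\Big(\frac{r-\rho}\tau\Big),\qquad\psi=\int_0^\rho v+sw .
\]
Then $0\leqslant v\leqslant Nr$ and $-N\leqslant v'\leqslant0$. Also $v'=-N$ for $\rho\leqslant r-\tau$, and $v=0$ for $\rho\geqslant r+\tau$. Thus $\psi$ is smooth off the diagonal.

On $\{|\rho-r|\leqslant\tau\}$ we have $v\leqslant2\tau|v'|$, $|\nabla^2\rho|\leqslant C/r$ and
\[
\nabla^2\psi=s\nabla^2w-|v'|\,d\rho\otimes d\rho+v\nabla^2\rho .
\]
The function $\Phi$ is Lipschitz, and it is uniformly elliptic on bounded sets. So on this region
\[
\Phi(W+\nabla^2\psi)\leqslant-\frac s2-c|v'|+\frac{C\tau}r|v'|,
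\]
with $c>0$ independent of $\tau$. We fix $\tau$ so small that
\begin{equation}\label{far}
\Phi(W+\nabla^2\psi)\leqslant-\frac s2\quad\text{on }\{\rho\geqslant r-\tau\}.
\end{equation}
We will prove the proposition with $\varepsilon=s/2$.

{\it Step 2: a perturbation of $L$.} Suppose that $\osc_L\theta<\varepsilon$, and that $|p-\hat\chi|>\delta$ on a nonempty open set $O\subset L$. Since $L$ is connected, there is $h\in C^\infty(L)$ with $\Delta h=1$ outside $O$. Let $L'$ be the graph of $\beta\,dh$ in a Weinstein chart of $L$. Its intersection points with $L$ are the critical points of $h$. At such a point outside $O$, formula \eqref{vartheta} gives $\theta'-\theta=\beta+O(\beta^2)$. So we can fix $\beta>0$ and $\varepsilon'<\varepsilon$ such that
\begin{gather}
\theta'>\theta\quad\text{on }L'\cap L\cap\{|p-\hat\chi|\leqslant\delta\},\label{strict}\\
\theta'(z')-\theta(z)\geqslant-\varepsilon'\quad\text{for all }z'\in L',\ z\in L.\label{lower}
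\end{gather}

{\it Step 3: the contradiction.} For large $j$, multiply $v$ by a cutoff function to obtain $v_j$ with $0\leqslant v_j\leqslant v$, $v_j=0$ near $0$, and $v_j=v$ on $[1/j,\infty)$. The function $\psi_j=\int_0^\rho v_j+sw$ is smooth on $X\times X$. Apply Lemma \ref{twopoint} to $\psi_j$ with $\sigma=1/j$. We obtain $\tilde\psi_j$, $z_j'$, $z_j$, $A$, $B$ and $m$. Put
\[
D_j=\theta'(z_j')-\theta(z_j),
\]
and let $\rho_j$ be the distance between the two base points. After passing to a subsequence, one of the following cases holds for all $j$.

{\it Case 1: $\rho_j\geqslant r-\tau$.} By \eqref{tp2}, Lemma \ref{alg}(1) on $X\times X$, and \eqref{far},
\[
\Phi(A)-\Phi(B)\leqslant\Phi(W+\nabla^2\tilde\psi_j)+m\pi\leqslant-\frac s2+m\pi+o(1).
\]
So $D_j\leqslant-\varepsilon+o(1)$ by \eqref{tp3}. This contradicts \eqref{lower}.

{\it Case 2: $1/j\leqslant\rho_j<r-\tau$.} Here $v_j'=-N$. By \eqref{second}, \eqref{schoice} and the choices of $N$ and $r$, for large $j$ we have
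\[
(W+\nabla^2\tilde\psi_j)(\xi,\xi+t\nu)\leqslant\tfrac3{10n}|\xi|^2-2t^2 .
\]
The positive index does not increase when we restrict a form to a subspace or make it smaller. So by \eqref{tp2}, the form
\[
\big(A-\tfrac3{10n}I\big)(\xi)-B(\xi+t\nu)+2t^2
\]
has $\ind_+\leqslant m$. Lemma \ref{alg}(2) and \eqref{tp3} give $D_j\leqslant-\frac{5\pi}6+\frac3{10}+o(1)$. This again contradicts \eqref{lower}.

{\it Case 3: $\rho_j<1/j$.} Here $w=0$ near the base point. We take $t=0$ in \eqref{second}, so that $v_j'$ does not contribute, and we get
\[
(W+\nabla^2\tilde\psi_j)(\xi,\xi)\leqslant o(1)|\xi|^2 .
\]
This also holds if $\rho_j=0$, since $\psi_j$ vanishes near the diagonal. Hence $\ind_+(A-o(1)I-B)\leqslant m$, and Lemma \ref{alg}(1) gives $D_j\leqslant o(1)$.

By \eqref{tp1}, both $p_j'-\hat\chi$ and $p_j-\hat\chi$ equal $-v_j(\rho_j)\nu+o(1)$, and $v_j\leqslant\delta$. So along a subsequence $z_j'$ and $z_j$ converge to the same point of $L'\cap L\cap\{|p-\hat\chi|\leqslant\delta\}$. At this point $\theta'\leqslant\theta$, which contradicts \eqref{strict}.
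\end{proof}

\subsection{The case of Calabi-Yau manifolds}\label{sec-CY}
Let $M$ be a compact Calabi-Yau manifold. We first recall a standard lower bound for the volume.

\begin{lem}\label{lowerdens}
There are $c,r_1>0$ such that every closed embedded Lagrangian with $|\theta|\leqslant\pi/3$ satisfies $\Vol(L\cap B_r(z))\geqslant cr^n$ for $z\in L$ and $r\leqslant r_1$.
\end{lem}

\begin{proof}
Put $m(r)=\Vol(L\cap B_r(z))$. For almost every small $r$, the isoperimetric inequality \cite{Fed} in a coordinate ball gives a current $S$ with boundary $\partial(L\cap B_r(z))$ and mass at most $Cm'(r)^{n/(n-1)}$. Since $\Omega$ is exact in that ball,
\[
\tfrac12m(r)\leqslant\int_{L\cap B_r(z)}\re\Omega=\int_S\re\Omega\leqslant Cm'(r)^{n/(n-1)} .
\]
Thus $(m^{1/n})'\geqslant C^{-1}$ almost everywhere, and we integrate.
\end{proof}

\begin{pro}\label{C0CY}
For every $\delta>0$ there is $\varepsilon>0$ with the following property. If $L$ is homologous to $\Sigma$, the pair $(\Sigma,L)$ is essential, and $|\theta_L|\leqslant\varepsilon$, then $L\subset U_\delta$.
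\end{pro}

\begin{proof}
Let $L_j$ be such Lagrangians with $\sup|\theta_{L_j}|\to0$. Then $\Vol(L_j)\to\Vol(\Sigma)$. By the Federer-Fleming theorem, a subsequence converges to an integral cycle $T$. The volume measures of $L_j$ have the same limit as the measures $\re\Omega|_{L_j}$. By lower semicontinuity of mass, this limit is $\|T\|$, and $T$ is calibrated by $\re\Omega$. Its mass is $\Vol(\Sigma)$. By Lemma \ref{lowerdens}, every limit of points $z_j\in L_j$ lies in $\spt T$. So it suffices to show that $\spt T=\Sigma$.

Suppose that $x\in\Sigma\setminus\spt T$. Then some ball $B_{2r}(x)$ is disjoint from $L_j$ for all large $j$. Choose $h\in C^\infty(\Sigma)$ with $\Delta h=1$ outside $B_r(x)$. For a fixed small $\beta>0$, the graph of $\beta\,dh$ has angle greater than $\beta/2$ outside $B_{2r}(x)$. Make it transverse to $L_j$ by a small Hamiltonian perturbation that keeps this property. There is an intersection point of degree zero, and there $\theta_{L_j}>\beta/2$ by \eqref{deg0}. This is impossible for large $j$.

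Hence $\Sigma\subset\spt T$. A calibrated integral cycle has density at least one at every point of its support, so $\|T\|(\Sigma)\geqslant\Vol(\Sigma)$. This is the whole mass of $T$. Therefore $\spt T=\Sigma$.
\end{proof}

\section{The long-time existence of the flow}\label{sec-5}

Let $\omega_n$ be the volume of the unit ball in $\R^n$. We fix $\eta=\eta(n)\in(0,\frac14)$ such that the following two statements hold. They are consequences of the regularity theorems of Allard \cite{Allard} and White \cite{White}, applied on balls of radius tending to infinity.
\begin{itemize}
\item[(A)] A stationary integral $n$-varifold in $\R^{2n}$ with density at most $1+2\eta$ at infinity is zero or a plane of multiplicity one.
\item[(W)] A smooth proper $n$-dimensional mean curvature flow in $\R^{2n}$, defined for $t\leqslant0$, is flat if all its Gaussian density ratios are at most $1+2\eta$.
\end{itemize}

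\subsection{The area ratios at all scales}
Let $\Omega_0=dz_1\wedge\dots\wedge dz_n$ on $\mathbb C^n$.

\begin{lem}\label{step}
There are $\kappa>0$ and $K\geqslant2$, depending only on $n$, with the following property. Let $T$ be an integral $n$-current without boundary in $B_K\subset\mathbb C^n$, such that $\re\Omega_0\geqslant1-\kappa$ on almost all of its oriented tangent planes. If
\begin{equation}\label{ratio}
\|T\|(B_r)\leqslant(1+\eta)\omega_nr^n
\end{equation}
for $1\leqslant r\leqslant K$, then \eqref{ratio} also holds for $\frac12\leqslant r\leqslant1$.
\end{lem}

\begin{proof}
Otherwise there are counterexamples $T_j$ with $\kappa=1/j$ and $K=j$, for which \eqref{ratio} fails at radii $r_j\in[\frac12,1]$. Pass to a subsequence such that $r_j\to r$ and $T_j$ converges to an integral cycle $T$ in $\mathbb C^n$. As in the proof of Proposition \ref{C0CY}, $T$ is calibrated by $\re\Omega_0$ and $\|T_j\|\to\|T\|$. So $T$ is stationary, with density at most $1+\eta$ at infinity. By (A) it is zero or a plane of multiplicity one. Therefore $\limsup\|T_j\|(B_{r_j})\leqslant\omega_nr^n$, which is a contradiction.
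\end{proof}

We now fix $\varepsilon_n\in(0,\pi/8)$ such that
\begin{equation}\label{epsn}
\cos2\varepsilon_n\geqslant1-\frac\kappa2\quad\text{and}\quad\frac1{\cos2\varepsilon_n}\leqslant1+\frac\eta4 .
\end{equation}
This is the constant of Theorem \ref{mainC}. We call a closed graded Lagrangian immersion {\it $\delta$-pinched} if it lies in $U_\delta$, has degree one, and satisfies $\osc\theta\leqslant\varepsilon_n$. Volumes are counted with multiplicity.

\begin{pro}\label{area}
There are $r_0>0$ and $\delta_0\in(0,\delta_*)$ such that every $\delta_0$-pinched $L$ has $\cos\theta>0$ and
\[
\Vol(L\cap B_r(z))\leqslant(1+2\eta)\omega_nr^n\quad\text{for all }z\in M,\ r\leqslant r_0 .
\]
In particular, $L$ is embedded.
\end{pro}

\begin{proof}
Retract $L$ to $\Sigma$ along the normal geodesics. Since the degree is one, Stokes' theorem gives, for every smooth $n$-form $\varphi$,
\begin{equation}\label{homotopy}
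\Big|\int_L\varphi-\int_\Sigma\varphi\Big|\leqslant C\delta_0\Vol(L)\sup_{U_{\delta_0}}|d\varphi| .
\end{equation}
Take $\varphi=\Omega$. We have $|\int_L\Omega|\geqslant\cos\varepsilon_n\Vol(L)$, and $\arg\int_L\Omega$ lies between $\min\theta$ and $\max\theta$ modulo $2\pi$. So for small $\delta_0$,
\[
\Vol(L)\leqslant2\Vol(\Sigma)\quad\text{and}\quad\cos\theta\geqslant\cos2\varepsilon_n .
\]

For $z$ near $\Sigma$, use normal coordinates at $z$ in which $\Omega(z)=\Omega_0$. Choose $r_0$, uniformly in $z$, such that the following hold.
\begin{itemize}
\item On $B_{r_0}(z)$, the Riemannian and Euclidean $n$-volumes differ by a factor of at most $1+\eta/4$.
\item On $B_{r_0}(z)$, every oriented plane with $\re\Omega\geqslant1-\kappa/2$ has $\re\Omega_0\geqslant1-\kappa$.
\item $\Vol(\Sigma\cap B_r(z))\leqslant(1+\eta/8)\omega_nr^n$ for $r\leqslant2r_0$.
\end{itemize}
Fix $\sigma\in(0,1)$ with $(1+\eta/8)(1+\sigma)^n<1+\eta/4$. For $r_0/K\leqslant r\leqslant r_0$, apply \eqref{homotopy} to $\zeta\re\Omega$, where $0\leqslant\zeta\leqslant1$ equals one on $B_r(z)$ and is supported in $B_{(1+\sigma)r}(z)$. If $\delta_0$ is small, we get
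\[
\cos2\varepsilon_n\Vol(L\cap B_r(z))\leqslant\Big(1+\frac\eta8\Big)(1+\sigma)^n\omega_nr^n+\frac{CK\delta_0}{\sigma r_0}\leqslant\Big(1+\frac\eta4\Big)\omega_nr^n .
\]

Let $T$ be the current of $L$ in these coordinates. Sheets of $L$ cannot cancel in $T$, because $\re\Omega>0$ on all of them. Since $(1+\eta/4)^3\leqslant1+\eta$, the Euclidean mass of $T$ satisfies \eqref{ratio} for $r_0/K\leqslant r\leqslant r_0$. Apply Lemma \ref{step} successively at the scales $2^{-j}r_0/K$, $j=0,1,2,\dots$. This gives \eqref{ratio} for all $r\leqslant r_0$. Returning to the Riemannian volume costs a factor $1+\eta/4$, which proves the estimate. Finally, a double point would have density at least $2>1+2\eta$.
\end{proof}

\subsection{The curvature estimate}

\begin{pro}\label{smoothing}
There is $\delta_1>0$ with the following property. If $L_0$ is $\delta$-pinched with $\delta\leqslant\delta_1$, then the flow exists on $[0,2]$, is embedded, and satisfies $|\II|^2\leqslant C/t$. For $1\leqslant t\leqslant2$, $L_t$ is the graph of a closed form $\chi_t$ on $\Sigma$ with
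\[
\|\chi_t\|_{C^0}\leqslant C\delta,\qquad\|\chi_t\|_{C^1}\leqslant\sigma_0,\qquad\|\chi_t\|_{C^k}\leqslant C_k .
\]
\end{pro}

\begin{proof}
Let $\delta_1<e^{-2C_0}\delta_0$. By Lemma \ref{dist} and the maximum principle for $\theta$, the slice $L_t$ is $e^{2C_0}\delta$-pinched as long as it exists and $t\leqslant2$. So Proposition \ref{area} applies at each of these times.

Suppose that $t|\II|^2$ has no bound that is uniform over all these flows. Then there are flows, points $z_j$ and times $t_j\leqslant2$ such that $t_jQ_j^2\to\infty$, where $Q_j=|\II|(z_j,t_j)$, and such that $(z_j,t_j)$ maximizes $t|\II|^2$ over $t\leqslant t_j$. In particular $Q_j\to\infty$.

Rescale parabolically by $Q_j$ about $(z_j,t_j)$. The new flows have $|\II|^2\leqslant2$ on $[-t_jQ_j^2/2,0]$. The ambient metrics converge to the Euclidean one, and the term $E$ tends to zero. By the derivative estimates and the area bounds, a subsequence converges smoothly to a proper mean curvature flow in $\R^{2n}$ for $t\leqslant0$, with $|\II|=1$ at the origin at time zero. All its area ratios are at most $1+2\eta$. The Gaussian density ratios are averages of area ratios, so they obey the same bound. This contradicts (W).

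Hence $|\II|^2\leqslant C/t$. So the flow exists on $[0,2]$, and all derivatives of $\II$ are bounded on $[1,2]$.

Let $1\leqslant t\leqslant2$. Along a unit speed geodesic of $L_t$, the fiber coordinate of the Weinstein chart is bounded by $C\delta$ and has bounded second derivative. Its first derivative is therefore at most $C\sqrt\delta$. After decreasing $\delta_1$, the bundle projection $L_t\to\Sigma$ is a covering map. It preserves orientation because $\cos\theta>0$, and it has degree one. So it is a diffeomorphism, and $L_t$ is the graph of a closed form with the stated bounds.
\end{proof}

\subsection{The long-time existence}

\begin{thm}\label{longtime}
There is $\delta\in(0,\delta_1]$ such that the flow of every $\delta$-pinched $L_0$ exists for all time and stays embedded. For $t\geqslant1$ it is the graph of $\chi^a+du_t$ for a fixed class $a$, and $du_t$ is bounded in every $C^k$, uniformly in $t$.
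\end{thm}

\begin{proof}
Let $a$ be the class of the form $\chi_1$ given by Proposition \ref{smoothing}. Then $|a|\le C\delta$, so Lemma \ref{ift} applies, and $\chi_1=\chi^a+du_1$ with $\osc u_1\leqslant C\delta$.

Suppose that $L_0,\dots,L_l$ are $\delta_1$-pinched for some integer $l\geqslant0$. Apply Proposition \ref{smoothing} at each of these times. The flow then exists on $[0,l+2]$. On $[1,l+2]$ it is the graph of $\chi_t$, with $\|\chi_t\|_{C^1}\leqslant\sigma_0$ and with $C^k$ bounds independent of $l$. By \eqref{graphflow}, we can write $\chi_t=\chi^a+du_t$, where
\begin{equation}\label{linear}
\partial_tu=\vartheta[\chi^a+du]-\vartheta[\chi^a]=a^{ij}u_{ij}+b^iu_i .
\end{equation}
The coefficients are obtained by integrating the linearization of $\vartheta$ along the segment from $\chi^a$ to $\chi_t$. They are bounded and uniformly elliptic.

The maximum principle gives $\osc u_t\leqslant\osc u_1\leqslant C\delta$. Interpolating with the $C^2$ bound for $u_t$, we get $\|\chi_t\|_{C^0}\leqslant C\sqrt\delta$, with $C$ independent of $l$. If $\delta$ is small, $L_{l+1}$ is therefore $\delta_1$-pinched. The theorem follows by induction on $l$.
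\end{proof}

\section{Exponential convergence}\label{sec-6}

\begin{thm}\label{expo}
In Theorem \ref{longtime}, there is $c>0$ such that $\|du_t\|_{C^k}\leqslant C_ke^{-ct}$ for all $k$ and all $t\geqslant1$.
\end{thm}

\begin{proof}
We use a Harnack inequality, as in \cite{JL}. For an integer $l\geqslant1$, the functions $\max u_l-u_t$ and $u_t-\min u_l$ are nonnegative solutions of the linear equation \eqref{linear} for $t\geqslant l$. By the Krylov-Safonov inequality \cite{KS} on the closed connected manifold $\Sigma$, there is $C>1$, independent of $l$, such that for all $x\in\Sigma$,
\begin{align*}
\max u_l-u_{l+1/2}(x)&\leqslant C(\max u_l-\max u_{l+1}),\\
u_{l+1/2}(x)-\min u_l&\leqslant C(\min u_{l+1}-\min u_l).
\end{align*}
Adding these gives $\osc u_{l+1}\leqslant(1-C^{-1})\osc u_l$. So $\osc u_t$ decays exponentially. Interpolation with the uniform higher order bounds completes the proof.
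\end{proof}

\noindent{\it Proof of Theorem \ref{mainC}.} By Theorems \ref{longtime} and \ref{expo}, the flow exists for all time, is embedded, and converges exponentially to the graph $\Sigma'$ of $\chi^a$. The flow on $[0,1]$, followed by the graphs of $\chi^a+(1-s)du_1$ for $0\leqslant s\leqslant1$, is an exact isotopy of embedded Lagrangians. Hence $L$ is Hamiltonian isotopic to $\Sigma'$. If $L$ is exact in the Weinstein chart, then so is $L_1$. In that case $a=0$ and $\Sigma'=\Sigma$. \hfill$\square$

\medskip

\noindent{\it Proof of Theorem \ref{mainA}.} Let $\delta$ be given by Theorem \ref{mainC}. By Proposition \ref{C0cot}, there is $\varepsilon\leqslant\varepsilon_n$ such that $\osc_L\theta<\varepsilon$ implies $L\subset U_\delta$. By Theorem \ref{FSS}, $L$ has degree $\pm1$. Reversing the orientation adds $\pi$ to the angle and does not change the flow, so we may assume that the degree is one. Theorem \ref{mainC} now applies, and $\Sigma'=\Sigma$ by exactness. \hfill$\square$

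\medskip

\noindent{\it Proof of Theorem \ref{mainB}.} Give $L$ the grading transported from $\Sigma$. Then both $(\Sigma,L)$ and $(L,\Sigma)$ are essential. Applying \eqref{deg0} to arbitrarily small transverse perturbations, we get $\min\theta_L\leqslant0\leqslant\max\theta_L$. Hence $|\theta_L|<\varepsilon$.

Let $\delta$ be given by Theorem \ref{mainC}. By Proposition \ref{C0CY}, we can choose $\varepsilon\leqslant\varepsilon_n$ such that $L\subset U_\delta$. Since $\Omega$ is closed and $\int_L\Omega=\int_\Sigma\Omega\neq0$, the degree of $L$ is one. By Theorem \ref{mainC}, the flow converges exponentially to a special Lagrangian $\Sigma'$ that is Hamiltonian isotopic to $L$, and hence to $\Sigma$.

It remains to identify $\Sigma'$. Apply the first paragraph to $\Sigma'$, whose angle is constant. It shows that the transported grading of $\Sigma'$ is zero. Proposition \ref{C0CY} then gives $\Sigma'\subset U_{\delta'}$ for every $\delta'>0$. Since $\Sigma'$ is closed and $\Sigma$ is connected, $\Sigma'=\Sigma$. \hfill$\square$

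\end{document}
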